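\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\SC}{\mathcal{C}}
\newcommand{\SE}{\mathcal{E}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SU}{\mathcal{U}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\SZ}{\mathcal{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\too}{\longrightarrow}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
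\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Babylonian tower theorem for affine Grassmannians]{Babylonian tower theorem for affine Grassmannians and moduli of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given any simple simply connected complex algebraic group, consider its affine flag variety and its affine Grassmannian. It is proved that every vector bundle of finite rank on the first is an iterated extension of line bundles, and that every vector bundle of finite rank on the second is an iterated extension of irreducible homogeneous bundles. No equivariance, stability or condition on the splitting along lines is assumed.

We also prove a Babylonian tower theorem for the moduli of stable bundles on a curve. When the genus is large, every vector bundle of bounded rank and bounded numerical invariants on the moduli space is built from the determinant line bundle and the universal bundle.
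\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective curve, and let $\SM(X,r,\xi)$ be the moduli stack of vector bundles on $X$ of rank $r$ and determinant $\xi$. Alfaya, Biswas, G\'omez and Mukhopadhyay \cite{ABGM} showed that this stack determines $X$ when the genus and the rank are at least two. Among their tools is the classification of the line bundles on the stack, which allows them to single out the semistable locus. In higher rank the curve itself becomes visible. The universal bundle $\SE$ gives one bundle $\SE_x$ for each $x\in X$, and in the coprime case these form a component of the moduli of bundles on the moduli space, by Narasimhan and Ramanan \cite{NR75} and Lange and Newstead \cite{LN05}. One is led to ask what the other vector bundles are.

For line bundles the answer has a local origin. Let $G$ be a simple simply connected complex group, with loop group $LG=G(\CC((z)))$. The moduli stack of $G$-bundles on any curve is a quotient of the affine Grassmannian $\Gr=LG/G(\CC[[z]])$, and every line bundle on $\Gr$ is a power of one ample line bundle $\SL$; see Mathieu \cite{Ma88}, Kumar, Narasimhan and Ramanathan \cite{KNR}, Beauville and Laszlo \cite{BL94}, Laszlo and Sorger \cite{LS97} and Faltings \cite{Fa03}. We know of no classification in the literature of the vector bundles on $\Gr$ of any rank greater than one, even for $G=\mathrm{SL}_2$.

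In this work we describe the vector bundles of all ranks on $\Gr$, and on every partial affine flag variety. For a dominant weight $\lambda$ of $G$, let $\SV_\lambda$ be the bundle on $\Gr$ associated to the corresponding irreducible representation of $G(\CC[[z]])$. The irreducible homogeneous bundles on $\Gr$ are the $\SL^k\otimes\SV_\lambda$, and $k$ is called the level.

\begin{theorem}[{Theorems \ref{thm:flag} and \ref{thm:main}}]\label{thm:intro}
Let $P\subset LG$ be a parahoric subgroup. Every vector bundle of finite rank on $LG/P$ has a filtration by subbundles whose successive quotients are irreducible homogeneous bundles of non-increasing level. In particular, every vector bundle on the affine flag variety is an iterated extension of line bundles, and every vector bundle on $\Gr$ is an iterated extension of the bundles $\SL^k\otimes\SV_\lambda$.
\end{theorem}

For instance, on the affine Grassmannian of $E_8$ all vector bundles of rank less than $248$ are direct sums of line bundles (Corollary \ref{cor:split}).

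The model for this statement is the Babylonian tower theorem of Barth and Van de Ven \cite{BV74}, Tyurin \cite{Ty76} and Sato \cite{Sa77}, according to which every vector bundle on $\PP^\infty$ splits. It was extended to limits of Grassmannians and related varieties by Sato \cite{Sa79}, by Donin and Penkov \cite{DP03} and by Penkov and Tikhomirov \cite{PT15}, and to principal bundles by Biswas, Coand\u{a} and Trautmann \cite{BCT}. The method of Tyurin and Sato needs infinite dimensional projective families of lines through a point. These give a bound for the splitting type on lines, and the maximal splitting type is then identified with the roots of the Chern polynomial. That method is not available here. The affine flag variety has only finitely many lines through each point, and no such bound is known in advance. Indeed, on $\Gr\times\PP^1$ the universal bundle has unbounded splitting type along the second factor.

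Theorem \ref{thm:intro} has a finite dimensional consequence, in which the genus takes over the role of the dimension of the projective space. Let $\SM^s(X,r,\xi)$ be the substack of stable bundles; any vector bundle on the moduli space pulls back to it. The height of a vector bundle on $\SM^s(X,r,\xi)$ measures its splitting type on a general Hecke curve and its second Chern class (Definition \ref{def:height}). For a semistable bundle it is bounded in terms of the rank, $c_1$ and $c_2$.

\begin{theorem}[{Theorem \ref{thm:genus}}]\label{thm:intro2}
Given $r\ge2$, $n$ and $D$, there exists $g_0$ with the following property. If $X$ has genus at least $g_0$, then every vector bundle of rank $n$ and height at most $D$ on $\SM^s(X,r,\xi)$ is an iterated extension of bundles of the form
$$\SL^k\otimes S^{\lambda_1}(\SE_{x_1})\otimes\cdots\otimes S^{\lambda_s}(\SE_{x_s}),$$
where $\SL$ is the determinant line bundle, the $x_j$ are distinct points of $X$ and the $S^{\lambda_j}$ are Schur functors.
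\end{theorem}

The closest earlier result that we know of is due to Biswas and G\'omez \cite{BG}, who proved that a bundle on the coprime moduli space is trivial if it is trivial on all Hecke curves.

The proof of Theorem \ref{thm:intro} has three parts. After the preliminaries of Section \ref{section:mero}, we show in Section \ref{section:curves} that, for $G=\mathrm{SL}_2$, a fixed twist of a given vector bundle is nef on all the curves which meet some open set.

In Section \ref{section:roots} we move the remaining curves with the loop group. It turns out that a twist proportional to $c$ makes the bundle nef away from codimension $c$. If $\zeta$ is the tautological class of the projectivized bundle and $h$ is the polarization, this makes the products $\prod_c(\zeta+\kappa c h)$ pseudo-effective, for a constant $\kappa$. Because $\sum 1/c$ diverges, these products approximate $e^{\tau\zeta/h}$, after normalization, for every $\tau\geq0$. Their positivity forces the Chern roots to be real and to dominate the slopes of all subsheaves.

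In Section \ref{section:main} this is compared with an opposite inequality of Bogomolov type. Equality must hold, and it produces the filtration. Theorem \ref{thm:intro2} is deduced in Section \ref{section:genus} by a compactness argument, which gives no explicit value of $g_0$.

\section{Meromorphic subbundles}\label{section:mero}

Let $I\subset LG$ be the standard Iwahori subgroup, and let $\Fl=LG/I$, with base point $o$. We refer to \cite{Ma88,Ku02,Fa03} for the facts in this paragraph and the next. The $I$-orbits in $\Fl$ are affine spaces, indexed by the affine Weyl group. Their closures are the Schubert varieties $Z_w$, which are projective, normal and Cohen--Macaulay. Each affine simple root $\alpha_i$, $0\le i\le l$, gives a $\PP^1$-bundle $\pi_i:\Fl\to Y_i$. Its fibers are called \emph{$i$-lines}, and $\ell_i$ is the one through $o$. The Schubert surfaces are the $Z_{ij}=\pi_j^{-1}\pi_j(\ell_i)$ with $i\ne j$. The surface $Z_{ij}$ is ruled by $j$-lines, and $\ell_i$ is a section of self-intersection $\langle\alpha_j,\alpha_i^\vee\rangle$. Every effective cycle is homologous to a nonnegative combination of Schubert varieties.

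Line bundles on $\Fl$, or on any $Z_w$ containing all the $\ell_i$, are classified by their degrees on the $\ell_i$. They are globally generated if these degrees are nonnegative. Let $H$ be the ample line bundle with all degrees equal to one. Write the coroot of the highest root as $\theta^\vee=\sum_{i\ge1}\nu_i\alpha_i^\vee$ and put $\nu_0=1$, so that $\sum_i\nu_i\langle\alpha_j,\alpha_i^\vee\rangle=0$ for all $j$. The \emph{level} of a line bundle $L$ is
$$\nu(L)=\sum_i\nu_i\deg(L|_{\ell_i}).$$
A \emph{homogeneous bundle} on $LG/P$ is a bundle associated to a finite dimensional algebraic representation of the preimage of $P$ in the Kac--Moody central extension of $LG$. On $\Fl$ it is an iterated extension of line bundles. The map $LG\to\Fl$ has sections over the translates of the opposite big cell, and these translates meet each $Z_w$ in an affine open set.

Open sets, regular functions and vector bundles on $\Fl$ are compatible systems of such objects on the $Z_w$. A vector bundle is locally trivial, because a basis of one fiber can be lifted successively to sections over the affine open sets above. Any two nonempty open sets meet, and \emph{general} means belonging to a suitable nonempty open set. If $Z$ is a projective $I$-stable subvariety and $y=\gamma o$ with $\gamma\in LG$, we write $yZ$ for $\gamma Z$. For an open set $U$, the condition $yZ\subset U$ is open in $y$.

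Let $S_m$ be the union of the Schubert varieties of dimension at most $m$.

\begin{lemma}\label{lemma:skeleton}
A closed subset of $\Fl$ disjoint from $S_m$ has codimension greater than $m$ in every Schubert variety.
\end{lemma}

\begin{proof}
The variety $S_k\setminus S_{k-1}$ is affine. So a closed subset of $S_k$ of dimension $d\ge1$ meets $S_{k-1}$ in dimension at least $d-1$. By iteration, it meets $S_m$ if $d\ge k-m$.
\end{proof}

An open set is \emph{large} if it contains a line of each type, or equivalently, if it contains $yS_1$ for general $y$. Let $\KK$ be the field of all functions regular on some nonempty open subset of $\Fl$. Let $\KK_y\subset\KK$ be the fraction field of the ring of functions regular near $y$. These subfields are needed because an element of $\KK$ may have poles of unbounded order as the Schubert variety grows.

\begin{definition}
Let $V$ be a vector bundle on a large open set $\Omega$. A \emph{meromorphic subbundle} of $V$ is a subspace of its generic fiber $V_\KK$ which is defined over $\KK_y$ for every $y\in\Omega$. A \emph{meromorphic bundle} is a quotient of one meromorphic subbundle by another. Subspaces of meromorphic bundles, and linear maps between them, are meromorphic if they are defined over each $\KK_y$.
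\end{definition}

Thus a meromorphic subbundle is a subbundle on a nonempty open set which, near every point of $\Omega$, is generically spanned by regular sections. Sums, intersections, duals, tensor products, kernels and images preserve meromorphy.

\begin{lemma}\label{lemma:det}
Let $W$ be a vector bundle on a large open set $\Omega$.
\begin{enumerate}
\item Suppose that $S_1\subset\Omega$, and that compatible line subbundles $\SN_w$ of $W$ are given on a neighborhood of $S_1$ in each $Z_w\supset S_1$. Then there are a line bundle $M$ on $\Fl$ and a homomorphism $\sigma:M\to W$ on $\Omega$ whose image is $\SN_w$ near $S_1$.
\item Let $\SN\subset W_\KK$ have rank one and be meromorphic on some large open subset of $\Omega$. Then $\SN$ is spanned by a homomorphism $\sigma:M\to W$ on $\Omega$, with $M$ a line bundle on $\Fl$, which has no zero on a general line of any type.
\end{enumerate}
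\end{lemma}

\begin{proof}
(1) The saturation of $\SN_w$ in $W|_{Z_w\cap\Omega}$ is reflexive of rank one. By Lemma \ref{lemma:skeleton} it defines a divisor class on $Z_w$. This class is represented by a divisor supported off the open cell, so the locus where it is not Cartier is closed and $I$-stable. This locus does not contain $o$, hence it is empty. The saturation is therefore the restriction of the line bundle $M$ whose degrees are the $\deg(\SN_w|_{\ell_i})$, which do not depend on $w$. Every map $M\to W$ on $Z_w\cap\Omega$ with image generically in $\SN_w$ is a constant multiple of the inclusion. So the inclusions are compatible once they are normalized at $o$.

(2) Let $\SN$ be a subbundle on $U\ne\emptyset$, and fix $i$. Let $O\subset Y_i$ be the open set of $i$-lines which lie in $\Omega$ and meet $U$. For $\ell\in O$, let $d(\ell)$ be the degree of the saturation of $\SN$ in $W|_\ell$.

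We claim that $d$ is bounded below. By hypothesis, some $i$-line $\ell^0$ is covered by finitely many open sets carrying sections $s_j$ which generically span $\SN$. Moving $\ell^0$, we may assume that $\ell^0\in O$ and that no $s_j$ vanishes identically on it. Join $\ell^0$ to any $\ell\in O$ by a smooth connected curve mapping to $O$. On the ruled surface over this curve, the saturation of $\SN$ is a line bundle $\SN'$, and the $s_j$ are local sections of it. So the zeros of $\SN'|_{\ell^0}\to W|_{\ell^0}$ are among those of the $s_j|_{\ell^0}$, with multiplicity. If the latter have $e$ zeros in total, then $d(\ell)\ge\deg(\SN'|_\ell)\ge d(\ell^0)-e$. This proves the claim.

Let $d_0$ be the minimum of $d$. Over the intersection of $O$ with a Schubert variety of $Y_i$, consider the projective scheme of nonzero maps $\SO_\ell(d_0)\to W|_\ell$, up to scalars, which land in $\SN$ over $U$. Its fiber over $\ell$ is a projective space of dimension $d(\ell)-d_0$. So the locus $d=d_0$ is open. Over it the projection is proper and bijective, hence has a section by normality. Thus $\SN$ extends to a subbundle on an open set containing the general $i$-line. Do this for all $i$, translate, and apply (1).
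\end{proof}

Consequently, each meromorphic subbundle $F$ of $V$ of rank $e$ has a \emph{Pl\"ucker section}
$$\sigma_F:M_F\too{\textstyle\bigwedge^e}V,$$
without zeros on general lines. Where $\sigma_F\neq0$, the kernel of $\sigma_F\wedge(\cdot)$ is a subbundle which extends $F$. The same map embeds any $F'/F$ in $\bigwedge^{e+1}V\otimes M_F^{-1}$. In particular, a meromorphic bundle is a vector bundle along general lines. Its \emph{level} is $\nu(F'/F)=\nu(M_{F'})-\nu(M_F)$, and its \emph{slope} is the level divided by the rank.

\begin{lemma}\label{lemma:sections}
Let $p:\SZ\to O$ be a flat projective family over an open subset of $\Fl$ or of $Y_i$, and let $u:E\to E'$ be a homomorphism of vector bundles on $\SZ$. Every point of $O$ has a neighborhood over which there are sections of $E$, annihilated by $u$, forming a basis of the kernel of $H^0(\SZ_y,E)\to H^0(\SZ_y,E')$ for general $y$.
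\end{lemma}

\begin{proof}
Let $A$ be a high power of a relatively ample line bundle. Near the given fiber, $A$ is generated by finitely many sections, say $a$ of them, and $E\otimes A$, $E\otimes A^2$ and $E'\otimes A$ have no higher cohomology on the fibers. By the Koszul complex, the kernel in question is the fiberwise kernel of a map of vector bundles
$$p_*(E\otimes A)^{\oplus a}\too p_*(E\otimes A^2)^{\oplus\binom a2}\oplus p_*(E'\otimes A)^{\oplus a}.$$
Cramer's rule gives the required sections.
\end{proof}

\begin{corollary}\label{cor:HN}
Suppose that $\Omega$ contains a translate of $S_2$, and let $Q$ be a meromorphic bundle on $\Omega$. The Harder--Narasimhan filtrations of $Q$ on the general $i$-lines come from a filtration of $Q$ by meromorphic subbundles.
\end{corollary}

\begin{proof}
Embed $Q$ in a vector bundle, and apply Lemma \ref{lemma:sections} to $\pi_i$ and the twists of $\sigma_Q\wedge(\cdot)$. This shows that the filtration is meromorphic on the union of the $i$-lines contained in $\Omega$. That union is large, so Lemma \ref{lemma:det}(2) gives meromorphy on $\Omega$.
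\end{proof}

\section{Restriction to curves through a general point}\label{section:curves}

In this section and the next one, $G=\mathrm{SL}_2$ and all bundles are defined on the whole of $\Fl$. A \emph{curve} is a morphism from a smooth connected projective curve $C$ to $\Fl$, and $\deg C$ is the degree of $H$ on it. The degree on $C$ of any fixed line bundle is $O(\deg C)$. The constants below are independent of the Schubert variety containing $C$.

The first lemma is a form of the Nullstellensatz. As in \cite{EL99}, it is checked on the normalized blow-up.

\begin{lemma}\label{lemma:zeros}
Let $\sigma$ be a nonzero section of a vector bundle $W$. There is a nonzero section $f$ of a line bundle on $\Fl$ such that, on every curve, $f$ vanishes at each point to at least the same order as $\sigma$.
\end{lemma}

\begin{proof}
Let $m=\rk W$, and let $\mathfrak a$ be the ideal of zeros of $\sigma$. Choose $Z_w\supset S_m$, and let
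$$\SZ=\{(y,x)\in\Fl\times\Fl\mid x\in yZ_w\},$$
with projections $p(y,x)=y$ and $q(y,x)=x$. Both are locally trivial, with fibers $Z_w$ and $Z_{w^{-1}}$. Take $y_0$ with $\sigma(y_0)\ne0$, and take $b\ge0$ such that $W^*\otimes H^b$ is globally generated and has no higher cohomology on $y_0Z_w$. By Lemma \ref{lemma:sections}, the images of
$$\sigma:H^0(yZ_w,W^*\otimes H^b)\too H^0(yZ_w,H^b)$$
for general $y$ form a nonzero meromorphic subbundle of the homogeneous bundle $p_*q^*H^b$. The latter is an iterated extension of line bundles, so this meromorphic subbundle contains one of rank one. Its Pl\"ucker section is a nonzero section $s$ of $p^*M^{-1}\otimes q^*H^b$, for some line bundle $M$. By construction, $s$ lies in the ideal $q^*\mathfrak a$ over $p^{-1}(U)$ for a nonempty open set $U$. After a translation we may assume that $o\in U$. Then the open set $U'=q(p^{-1}(U))$ contains $S_m$.

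Now regard $s$ as a section of the homogeneous bundle $H^b\otimes q_*p^*M^{-1}$. Filter this bundle with line bundle quotients. Let $f$ be the image of $s$ in the top quotient of the smallest step containing $s$.

Consider an arc $\operatorname{Spec}\CC[[t]]\to U'$ along which $\mathfrak a\subset(t^e)$. On the pullback of $q$ to the arc, $s$ is divisible by $t^e$ on an open set meeting the closed fiber. This fiber is integral, so $s$ is divisible by $t^e$ everywhere. Hence so is $f$.

Finally, take any Schubert variety on which $\sigma\ne0$, and the normalized blow-up of $\mathfrak a$ on it. Its fibers have dimension at most $m-1$. So each prime component of the divisor defined by $\mathfrak a$ has an image of codimension at most $m$, which meets $U'$ by Lemma \ref{lemma:skeleton}. Testing with a general arc transverse to each component, we see that $f$ lies in the ideal generated by $\mathfrak a$ on the normalized blow-up. Every curve in the Schubert variety lifts to this blow-up after a finite cover, and the lemma follows.
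\end{proof}

\begin{corollary}\label{cor:degree}
Let $F$ be a meromorphic subbundle of $V$. For all curves $C$ meeting a suitable nonempty open set, the subbundle $F_C\subset V|_C$ generated by $F$ satisfies $|\deg F_C|=O(\deg C)$.
\end{corollary}

\begin{proof}
The degree of $F_C$ is that of $M_F|_C$ plus the number of zeros of $\sigma_F|_C$. Apply Lemma \ref{lemma:zeros} to $\sigma_F$, and take the open set $f\neq0$.
\end{proof}

A nonzero meromorphic bundle is \emph{irreducible} if it has no proper nonzero meromorphic subbundle. The next proof imitates two constructions from differential geometry, the radial gauge and the generation of holonomy by curvature.

\begin{lemma}\label{lemma:curvature}
If $Q$ is an irreducible meromorphic bundle, then $\End Q$ has a filtration by meromorphic subbundles with quotients of rank one.
\end{lemma}

\begin{proof}
Embed $Q$ in a vector bundle $W$. By Corollary \ref{cor:HN}, $Q$ is semistable on general lines of both types. After twisting, we may assume that it is trivial on them. Call a line \emph{good} if $\sigma_Q$ has no zero on it and $Q$ is trivial on it. Along a good line, the fibers of $Q$ are canonically identified. Let $U$ be the nonempty open set of points through which both lines are good.

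Fix $w$, with reduced word $s_{i_1}\cdots s_{i_m}$. The Bott--Samelson variety $\widetilde Z_w$ parametrizes the galleries $(o=y_0,y_1,\ldots,y_m)$ in which $y_{k-1}$ and $y_k$ lie on an $i_k$-line. The map $y_m:\widetilde Z_w\to Z_w$ is birational. The negative simple root groups give an affine chart around the constant gallery, with coordinate ring $B=\CC[t_1,\ldots,t_m]$. This chart dominates the intersection of $Z_w$ with the opposite big cell, whose coordinate ring is thus a subring $A\subset B$. It is a graded subring, since rescaling the $t_k$ is induced by the principal grading of $LG$. Choose a graded complement, $B=A\oplus R$, and denote the completions by $\widehat A\subset\widehat B$.

Let $y=\gamma o\in U$. Transport along good lines trivializes the pullback of $Q$ near the constant gallery of $\gamma\widetilde Z_w$. In this trivialization, a formal frame of $Q|_{\gamma Z_w}$ at $y$, equal to the identity of $Q_y$ at $y$, becomes a series $\Phi\in\End(Q_y)\otimes\widehat B$ with constant term $1$. A change of frame multiplies $\Phi$ on the right by an arbitrary element of $1+\End(Q_y)\otimes\widehat A_{>0}$. By induction on the degree, there is a unique frame for which the series has the form
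\begin{equation}\label{eq:normal}
\Psi(\gamma)=1+\sum_{d>0}\Psi_d(\gamma),\qquad\Psi_d(\gamma)\in\End(Q_y)\otimes R_d.
\end{equation}

We check how $\Psi_d$ depends on $\gamma$. It is a universal polynomial in the coefficients of $\Phi$ of degree at most $d$, so it is regular over $U$. By Lemma \ref{lemma:sections}, near \emph{any} point of $\Fl$ there is, for each $i$, a meromorphic frame of $Q$ which is constant along good $i$-lines. In these frames, $\Phi$ is a product of meromorphic transition matrices evaluated at the points of the gallery. Hence, along a local section of $LG\to\Fl$, its Taylor coefficients are meromorphic in $y$, and so is $\Psi_d$. Replacing $\gamma$ by $\gamma b$, with $b\in I$, transforms $\Phi$ by the action of $b$ on $\widehat B$. This action is algebraic on $B/B_{>d}$. So the coefficients of $b\mapsto\Psi_d(\gamma b)$ lie in a fixed finite dimensional $I$-stable space of functions on $I$. It follows that $\Psi_d$ defines a meromorphic homomorphism
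$$\SU_{w,d}\too\End Q,$$
regular on $U$, where $\SU_{w,d}$ is a homogeneous bundle. Its image at $y\in U$ is spanned by the coefficients of the $\Psi_d(\gamma)$ with $\gamma o=y$.

Fix $y=\gamma o\in U$. We claim that the coefficients of the $\Psi_d(\gamma)$, for all $w$ and $d$, generate the algebra $\End(Q_y)$. By Burnside's theorem, it is enough to exclude a common invariant subspace $0\ne E\subsetneq Q_y$. Transporting $E$ gives a subbundle of $Q$ near the constant gallery, hence a rational section $E_w$ of a Grassmann bundle over $\gamma Z_w$. Since $\Psi(\gamma)$ preserves $E$, this subbundle is formally the image of $E\otimes\widehat A$ under the frame \eqref{eq:normal}. So the affine coordinates of $E_w$ are rational functions which lie in $\widehat A$, and they are therefore regular at $y$. The $E_w$ are compatible, because $Z_v\subset Z_w$ is induced by an inclusion $\widetilde Z_v\subset\widetilde Z_w$ which respects the transport.

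If $w$ ends in $s_i$, then $E_w$ is constant along the general $i$-line of $\gamma Z_w$. It is then pulled back from $\pi_i(\gamma Z_w)$, and being regular at $y$, it is regular along the whole $i$-line through $y$. Such $w$ are cofinal for each $i$. Hence every $E_w$ is regular near $yS_1$. Lemma \ref{lemma:det}(1), applied to the $\det E_w$, now produces a meromorphic subbundle of $Q$ of rank $\dim E$. This contradiction proves the claim.

By the claim, a finite sum of tensor products of the $\SU_{w,d}$ maps onto $\End Q$ at $y$, and hence generically. This sum is an iterated extension of line bundles, and the image of its filtration is the one required.
\end{proof}

\begin{proposition}\label{prop:almostnef}
For every vector bundle $V$ on $\Fl$ there are an integer $k$ and a nonempty open set $U$ such that $V\otimes H^k$ is nef on every curve meeting $U$.
\end{proposition}

\begin{proof}
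Filter $V$ by meromorphic subbundles with irreducible quotients $Q_j$. Each $\End Q_j$ is a subquotient of $\End V$, so the filtration in Lemma \ref{lemma:curvature} comes from meromorphic subbundles of $\End V$. Apply Corollary \ref{cor:degree} to all these finitely many subbundles. For $C$ meeting a suitable $U$, we obtain a filtration of $V|_C$ whose quotients $Q_{j,C}$ have degree $O(\deg C)$. Moreover, $\End Q_{j,C}$ is an iterated extension of line bundles of degree $O(\deg C)$. Hence
$$\mu_{\max}(Q_{j,C})-\mu_{\min}(Q_{j,C})\le\mu_{\max}(\End Q_{j,C})=O(\deg C).$$
So $\mu_{\min}(V|_C)\ge-k\deg C$ for a constant $k$. As this also holds on all finite covers of $C$, the proposition follows.
\end{proof}

\section{Positivity and the Chern roots}\label{section:roots}

We keep $G=\mathrm{SL}_2$. Let $\omega_0,\omega_1\in H^2(\Fl,\RR)$ be the basis dual to $\ell_0,\ell_1$, and put $h=(\omega_0+\omega_1)/2$ and $\eta=(\omega_1-\omega_0)/2$. The space $\Fl$ has the homotopy type of $\Omega S^3\times S^2$, and
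$$H^*(\Fl,\RR)=\RR[h,\eta]/(\eta^2).$$
We have $c_1(L)\equiv\nu(L)h$ modulo $\eta$. The \emph{Chern roots} of a vector bundle $V$ of rank $n$ are the complex numbers $a_1,\ldots,a_n$ defined by
$$c(V)\equiv\prod_k(1+a_kh)\pmod\eta.$$
They do not change when $V$ is translated by an element of $LG$.

A homology class is pseudo-effective if it is a limit of classes of effective real cycles. Since $h\pm\eta$ are nef, a pseudo-effective class $\delta$ of complex dimension $d\ge1$ on a Schubert variety satisfies $(h\pm\eta)^d\cdot\delta\ge0$. That is,
\begin{equation}\label{eq:eta}
|\eta h^{d-1}\cdot\delta|\le\frac1d\,h^d\cdot\delta.
\end{equation}

\begin{lemma}\label{lemma:surface}
Let $T$ be a smooth projective surface, and let $C\subset T$ be a smooth connected fiber of a morphism to a curve. Let $E$ be a vector bundle of rank $n$ on $T$ with $\det E$ nef, such that $E$ is nef on all curves meeting some nonempty open set. Then every line bundle quotient $L$ of $E|_C$ satisfies
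$$\deg L\ge-c_2(E)-(n-2)\,c_1(E)\cdot C.$$
\end{lemma}

\begin{proof}
Miyaoka's inequality \cite[Theorem 6.1]{Mi87} says that $c_2\ge0$ for a torsion-free sheaf on $T$ with nef determinant, all of whose torsion-free quotients have nonnegative degree for every polarization. Let $E'=\ker(E\to L)\otimes\SO_T(C)$. It contains $E$ as a subsheaf of full rank, and $c_1(E')=c_1(E)+(n-1)C$ is nef. So the inequality applies, and it reads
$$0\le c_2(E')=c_2(E)+(n-2)\,c_1(E)\cdot C+\deg L.\qedhere$$
\end{proof}

For each $N$, fix a Schubert variety $Z_N$ of dimension $N$. For a vector bundle $W$, let $\PP_N(W)$ be the bundle of one dimensional quotients of $W|_{Z_N}$, and let $\zeta=c_1(\SO(1))$.

\begin{proposition}\label{prop:moving}
After replacing $W$ by a translate, there exists $\kappa>0$ with the following property. For all integers $c\ge1$ and $N\ge2c$, there is a closed subset $B\subset Z_N$ of codimension at least $c$ such that $\zeta+\kappa ch$ has nonnegative degree on every irreducible curve in $\PP_N(W)$ not lying over $B$.
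\end{proposition}

\begin{proof}
By Proposition \ref{prop:almostnef}, some $E=W\otimes H^k$ is nef on all curves meeting a nonempty open set $U$. We translate so that $o\in U$. The line bundle $\det E$ is nef, because it has nonnegative degree on general lines. The closed set
$$D=\{y\in\Fl\mid yS_{c-1}\cap U=\emptyset\}$$
is disjoint from $S_{c-1}$, since $o\in yS_{c-1}$ for $y\in S_{c-1}$. So it has codimension at least $c$ in each Schubert variety.

The points of $\Fl$ are the edges of the Bruhat--Tits tree. A point $x$ in a cell of dimension $p$ is the end of a unique geodesic $o=x_0,x_1,\ldots,x_p=x$. For $p>c$, the map $x\mapsto x_{p-c}$ is a fibration of this cell over a cell of dimension $p-c$. Let $B$ be the closure of the union of $S_{N-c}$ with the set of $x\in Z_N$ such that $p>N-c$ and $x_{p-c}\in D$. It has codimension at least $c$.

Let $C\to Z_N$ be a nonconstant curve whose image is not contained in $B$. It is enough to prove that each line bundle quotient $L$ of $E|_C$ has $\deg L\ge-\kappa'c\deg C$, with $\kappa'$ depending only on $E$.

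Let $x$ be a general point of the image of $C$. It lies in a cell of dimension $p>c$, whose closure contains the image of $C$. Write $x_j=\{v_{j-1},v_j\}$ for $j\geq1$, where $v_0$ is a vertex of $o$. Choose a basis in which $v_0$ is the class of the lattice $\Lambda_0=\CC[[z]]^2$. The group $1+z^{p-c}\operatorname{Mat}_2(\CC[[z]])$ fixes $o$, and it acts transitively on the fiber of $x\mapsto x_{p-c}$ through $x$. The closure of this fiber is the translate by $x_{p-c}$ of a $c$-dimensional Schubert variety, so it contains $x_{p-c}S_{c-1}$. Since $x_{p-c}\notin D$, the fiber meets $U$. Hence there is a matrix $A$ over $\CC[[z]]$ such that the image of
$$C\times\mathbb A^1\too\Fl,\qquad(x',t)\longmapsto(1+tz^{p-c}A)\,x',$$
meets $U$.

We bound the degree of this map in $t$. The two vertices of an edge in the closure of the cell are represented by lattices $z^j\Lambda_0\subset\Lambda\subset\Lambda_0$ of colength $j$, for $j=p-1$ and $j=p$. The bundle $H$ is the product of the two corresponding Pl\"ucker line bundles. The operator $z^{p-c}A$ has rank at most $2c$ on $\Lambda_0/z^j\Lambda_0$, so $\bigwedge^j(1+tz^{p-c}A)$ has degree at most $2c$ in $t$. The map is therefore given by sections of $H|_C\boxtimes\SO_{\PP^1}(4c)$.

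Resolve it to a morphism $T\to\Fl$ by blowing up $C\times\PP^1$ over $t=\infty$. On $T$, both $H|_C\boxtimes\SO(4c)$ and $H$ are nef, and their difference is effective. Hence
$$H^2\cdot T\le8c\deg C.$$
The image of $T$ is homologous to a nonnegative combination of the two Schubert surfaces. So $c_2(E)\cdot T$ is at most a constant times $H^2\cdot T$. Also $c_1(E)\cdot C=O(\deg C)$. Lemma \ref{lemma:surface}, applied to the fiber $t=0$, completes the proof.
\end{proof}

We now multiply these classes, in the manner of Demailly's self-intersection inequality \cite{De92}. The linear growth in $c$ is what makes the second part of the next lemma hold for all $\tau$.

\begin{lemma}\label{lemma:exponential}
Let $W$ and $\kappa$ be as in Proposition \ref{prop:moving}. For infinitely many $N$, let $\Sigma_N$ be an effective real cycle on $\PP_N(W)$, of codimension $e$ independent of $N$. Put
$$m_j(N)=\zeta^jh^{\dim\Sigma_N-j}\cdot\Sigma_N.$$
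\begin{enumerate}
\item If $e<c_0\le c_1\le N/2$, then $\prod_{c=c_0}^{c_1}(\zeta+\kappa ch)\cdot\Sigma_N$ is pseudo-effective.
\item Suppose that $m_j(N)$ tends to a limit $m_j$ for each $j$, and that $|m_j|$ grows at most exponentially. Then $\sum_jm_j\tau^j/j!\ge0$ for all $\tau\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An irreducible subvariety $Y\subset\PP_N(W)$ of codimension less than $c$ does not lie over the set $B$. So $\zeta+\kappa ch$ is nonnegative on every covering family of curves on a resolution of $Y$. By \cite[Theorem 0.2]{BDPP}, a divisor class with this property is pseudo-effective. Thus multiplication by $\zeta+\kappa ch$ preserves pseudo-effectivity of classes of codimension less than $c$. Now use induction on $c_1$.

(2) Intersect the class in (1) with a power of $h$, and let $N$ tend to infinity. This gives
$$\sum_jm_j\,\varepsilon_j\Big(\frac1{\kappa c_0},\ldots,\frac1{\kappa c_1}\Big)\ge0,$$
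where the $\varepsilon_j$ are the elementary symmetric functions. Let $c_0\to\infty$, with $c_1=\lfloor e^{\kappa\tau}c_0\rfloor$. Then $\varepsilon_j\to\tau^j/j!$, and $0\le\varepsilon_j\le\varepsilon_1^j/j!$. The assertion follows by dominated convergence.
\end{proof}

\begin{theorem}\label{thm:roots}
Let $V$ be a vector bundle of rank $n$ on the affine flag variety of $\mathrm{SL}_2$.
\begin{enumerate}
\item The Chern roots of $V$ are real.
\item Order them as $a_1\ge\cdots\ge a_n$. If a line bundle $M$ admits a nonzero homomorphism to $\bigwedge^eV$, then $\nu(M)\le a_1+\cdots+a_e$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may translate $V$ freely, so Lemma \ref{lemma:exponential} applies to the bundles $W$ below.

(1) Take integers $\lambda_1>\cdots>\lambda_n>0$, and let $W=S^\lambda V$. Let $\Sigma_N\subset\PP_N(W)$ be the full flag bundle of $V|_{Z_N}$, with coefficient $1/(h^N\cdot Z_N)$. By the push-forward formula for flag bundles and \eqref{eq:eta}, the $m_j(N)$ converge, and
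$$\sum_jm_j\frac{\tau^j}{j!}=\Delta(\tau\lambda_1,\ldots,\tau\lambda_n),\qquad\Delta(t_1,\ldots,t_n)=\frac{\det(e^{t_ia_k})}{\prod_{i<k}(a_i-a_k)}.$$
Here $\Delta$ is defined by continuity if some roots coincide. By Lemma \ref{lemma:exponential} and density, $\Delta\ge0$ whenever $t_1>\cdots>t_n>0$.

We finish with the classical argument for Chebyshev systems. Up to a nonzero real constant, $\Delta$ equals $\det(\varphi_k(t_i))$, where the $\varphi_k$ are a real basis of the solutions of $\prod_k(d/dt-a_k)\varphi=0$. Suppose that some root is not real. Then there is a solution $\varphi=e^{at}\sin(bt)$ with $b\neq0$. Choose $t_0>\cdots>t_n>0$ such that the $\varphi(t_i)$ alternate in sign. After a small perturbation, all the numbers $\Delta(t_0,\ldots,\widehat{t_i},\ldots,t_n)$ are positive. But $\varphi$ is a combination of the $\varphi_k$, so expanding a vanishing determinant gives
$$\sum_i(-1)^i\varphi(t_i)\,\Delta(t_0,\ldots,\widehat{t_i},\ldots,t_n)=0.$$
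All the terms have the same sign, which is a contradiction.

(2) Replace $V$ by $\bigwedge^eV\otimes M^{-1}$, and call its rank $n$ again. We must show that a bundle $V$ with a nonzero section has a nonnegative root. Suppose instead that all the roots of $W=V^*$ are positive. For large $N$, the section gives a nonzero map $W\to\SO_{Z_N}$. Let $\Sigma_N\subset\PP_N(W)$ be the blow-up of its image. Then $\zeta|_{\Sigma_N}=-E_N$ for an effective divisor $E_N$. Rescale both cycles by the same positive number, so that $\max_{j<n}|m_j(N)|=1$.

Put $m'_j(N)=\eta\zeta^jh^{N-j-1}\cdot\Sigma_N$. The class $\zeta^j$ is a linear combination of the products $h^{j-i}\prod_{c=n}^{n+i-1}(\zeta+\kappa ch)$ with $0\le i\le j$, and the coefficients are independent of $N$. By Lemma \ref{lemma:exponential}(1) and \eqref{eq:eta}, there are constants $K_j$ such that, for large $N$,
$$|m'_j(N)|\le\frac{K_j}N\max_{i\le j}|m_i(N)|.$$
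The relation $\sum_i(-1)^ic_i(W)\zeta^{n-i}=0$ expresses $m_{j+n}(N)$ as a fixed linear combination of the $m_i(N)$ and $m'_i(N)$ with $j\le i<j+n$. So each sequence $m_j(N)$ is bounded, and $m'_j(N)\to0$. Along a subsequence, the $m_j(N)$ converge to a nonzero solution $(m_j)$ of the linear recurrence whose characteristic roots are the Chern roots of $W$.

Thus $\phi(\tau)=\sum m_j\tau^j/j!$ is a nonzero exponential polynomial with positive real exponents. It is therefore unbounded on $[0,\infty)$. On the other hand, Lemma \ref{lemma:exponential}(2) applied to $\Sigma_N$ and to $E_N$ gives $\phi\ge0$ and $-\phi'\ge0$ there. This contradiction completes the proof.
\end{proof}

\section{Proof of the Babylonian tower theorem}\label{section:main}

Let $G$ again be any simple simply connected group. The highest root gives a homomorphism $\mathrm{SL}_2\to G$, and hence a map $\iota:\Fl_{\mathrm{SL}_2}\to\Fl$. It sends the class $\ell_0+\ell_1$ to $\sum\nu_i\ell_i$, so $\iota^*$ preserves levels. For $x\in H^4(\Fl,\RR)$, put
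$$\langle x\rangle=\sum_{i\ne j}\nu_i\nu_j\;x\cdot Z_{ij}.$$
If a line bundle $L$ has degrees $d_i$ on the $\ell_i$, then $c_1(L)^2\cdot Z_{ij}=2d_id_j-\langle\alpha_j,\alpha_i^\vee\rangle d_j^2$. For fixed $j$, this gives
\begin{equation}\label{eq:square}
\sum_{i\ne j}\nu_i\;c_1(L)^2\cdot Z_{ij}=2d_j\,\nu(L).
\end{equation}
In particular, $\langle c_1(L)^2\rangle=2\nu(L)^2$.

\begin{lemma}\label{lemma:compare}
If $a_1,\ldots,a_n$ are the Chern roots of $\iota^*V$, then $\langle\ch_2(V)\rangle=\sum a_k^2$.
\end{lemma}

\begin{proof}
For $G=\mathrm{SL}_2$ this holds because $\langle h^2\rangle=2$ and $\langle h\eta\rangle=0$. So it is enough to prove that $\langle\iota^*x\rangle=\langle x\rangle$.

The class $\ell_0+\ell_1$ in $\Fl_{\mathrm{SL}_2}$ is represented by a sphere. The group of polynomial loops in $\mathrm{SU}(2)$ is a circle bundle over $\Fl_{\mathrm{SL}_2}$, with Euler class $\pm2\eta$. This class vanishes on the sphere, so the sphere lifts to a map $\beta$ from $S^2$ to the loop group. In $\Fl$, the cycle $(s,t)\mapsto\beta(s)\beta(t)o$ is homologous to $\sum_j\nu_j\,\beta(S^2)\ell_j$. The cycle $\beta(S^2)\ell_j$ is the family of $j$-lines through the points $\beta(s)o$, so its class is $\sum_{i\ne j}\nu_iZ_{ij}$. Hence $\langle x\rangle$ is the value of $x$ on the cycle $\beta(s)\beta(t)o$. The same description holds in $\Fl_{\mathrm{SL}_2}$, and $\iota$ maps one cycle to the other.
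\end{proof}

\begin{lemma}\label{lemma:ruled}
Let $R$ be a torsion-free sheaf of rank $e$ on $Z_{ij}$ which is isomorphic to $\SO(b)^{\oplus e}$ on the general $j$-line. Then $c_1(R)^2/2e-\ch_2(R)\ge0$. If equality holds, then $R$ is locally free, and it is isomorphic to $\SO(b)^{\oplus e}$ on every $j$-line.
\end{lemma}

\begin{proof}
Twist so that $b=-1$. Then $\pi_{j*}R=0$, and by Riemann--Roch the expression equals $-\chi(R)$. This is the length of $R^1\pi_{j*}R$. If it vanishes, then the restriction of $R$ to each fiber has no cohomology, so it is $\SO(-1)^{\oplus e}$. As $R$ is flat over the base, it is locally free.
\end{proof}

The following criterion is stated for open sets, with a view to Section \ref{section:genus}.

\begin{proposition}\label{prop:criterion}
Let $V$ be a vector bundle of rank $n$ on an open set $\Omega\supset S_2$. Suppose that there are real numbers $a_1\ge\cdots\ge a_n$ such that
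\begin{enumerate}
\item $\nu(V)=\sum a_k$ and $\langle\ch_2(V)\rangle=\sum a_k^2$;
\item $\nu(M)\le a_1+\cdots+a_e$ for every line bundle $M$ on $\Fl$ with a nonzero homomorphism to $\bigwedge^eV$ on $\Omega$.
\end{enumerate}
Then $V$ extends to a vector bundle on $\Fl$ which has a filtration by subbundles whose successive quotients are line bundles of levels $a_1,\ldots,a_n$.
\end{proposition}

\begin{proof}
Define meromorphic subbundles $0=F_0\subset F_1\subset\cdots\subset F_p=V_\KK$ as follows. Let $Q_k=F_k/F_{k-1}$ have maximal slope among the nonzero meromorphic subbundles of $V_\KK/F_{k-1}$, and minimal rank subject to this. The maximum exists by (2). The slopes $\mu_k$ of the $Q_k$ are non-increasing, and each proper nonzero meromorphic subbundle of $Q_k$ has slope less than $\mu_k$.

Let $u_1\ge\cdots\ge u_n$ be the list in which $\mu_k$ is repeated $\rk Q_k$ times. By (2), we have $\sum_{k\le e}u_k\le\sum_{k\le e}a_k$ when $e$ is the rank of one of the subbundles. The same then holds for all $e$ by concavity, with equality for $e=n$. Summation by parts gives $\sum u_k(a_k-u_k)\ge0$, and hence
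\begin{equation}\label{eq:lower}
\langle\ch_2(V)\rangle=\sum a_k^2\ \ge\ \sum u_k^2+\sum(a_k-u_k)^2.
\end{equation}

We now prove an opposite inequality. For each $j$, refine the filtration by the Harder--Narasimhan filtrations of the $Q_k$ along general $j$-lines (Corollary \ref{cor:HN}). After a general translation, we may assume that none of the resulting Pl\"ucker sections vanishes anywhere on $S_1$, and that all the quotients have their general splitting type on each $\ell_i$.

Fix $j$. Let $Q_{ks}$ be the quotients of the refinement of $Q_k$, with ranks $r_{ks}$ and slopes $\mu_{ks}$. On a general $j$-line, $Q_{ks}$ is $\SO(b_{ks})^{\oplus r_{ks}}$, where $b_{k1}>b_{k2}>\cdots$. Since $Z_{ij}\setminus S_1$ is affine, the Pl\"ucker sections have finitely many zeros on $Z_{ij}$. So they define a filtration of $V|_{Z_{ij}}$ with torsion-free quotients, whose determinants are the restrictions of the line bundles $\det Q_{ks}$. Lemma \ref{lemma:ruled} and \eqref{eq:square} give
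\begin{equation}\label{eq:upper}
\sum_{i\ne j}\nu_i\,\ch_2(V)\cdot Z_{ij}\ \le\ \sum_{k,s}r_{ks}b_{ks}\mu_{ks}\ \le\ \sum_k\mu_k\deg(Q_k|_{\ell_j}).
\end{equation}
For the second inequality, note that the sum $\sum_sr_{ks}(\mu_{ks}-\mu_k)$ is zero and that its proper partial sums are negative. Summation by parts then gives $\sum_sr_{ks}b_{ks}(\mu_{ks}-\mu_k)\le0$, with equality only if there is a single index $s$.

Multiply \eqref{eq:upper} by $\nu_j$ and add over $j$. We get $\langle\ch_2(V)\rangle\le\sum_k\mu_k\nu(Q_k)=\sum u_k^2$. Comparison with \eqref{eq:lower} shows that $u_k=a_k$ for all $k$, and that equality holds throughout \eqref{eq:upper}. Thus the refinements are trivial. By Lemma \ref{lemma:ruled}, on each $Z_{ij}$ the $F_k$ are subbundles and the $Q_k$ are semistable on every $j$-line. In particular, the open set $U$ where no $\sigma_{F_k}$ vanishes contains $S_2$.

Let $L_k$ be the line bundle for which $Q=Q_k\otimes L_k^{-1}$ is trivial on each $\ell_i$. Every line meeting $S_1$ lies in $U$, and $Q$ is trivial on it. We claim that $Q$ is trivial on $Z_w\cap U$ for every $w$, and argue by induction on the length. Write $w=vs_j$ with $v<w$. Then $Z_w$ is a $\PP^1$-bundle over the normal variety $\pi_j(Z_w)$, and $Z_v$ maps birationally onto this variety. Let $O\subset\pi_j(Z_w)$ be the open set of lines which lie in $U$ and on which $Q$ is trivial. Over $O$ we have $Q=\pi_j^*R$ for a vector bundle $R$. By induction, the pullback of $R$ by the proper birational map $Z_v\cap\pi_j^{-1}(O)\to O$ is trivial. So $R$ is trivial, by the projection formula. The complement of $\pi_j^{-1}(O)$ in $Z_w$ is disjoint from $S_1$, so it has codimension at least two. The claim follows by normality.

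Normalized at $o$, these trivializations are compatible. Hence $Q_k$ is a direct sum of copies of $L_k$ on $U$, and $V|_U$ is an iterated extension of line bundles of levels $a_1,\ldots,a_n$. By Lemma \ref{lemma:skeleton}, $Z_w\setminus U$ has codimension at least three in the Cohen--Macaulay variety $Z_w$. So restriction to $Z_w\cap U$ is bijective on $H^0$ and $H^1$ of any vector bundle. Therefore the successive extensions extend uniquely to each $Z_w$, and these extensions are compatible. The resulting bundle on $\Fl$ agrees with $V$ on $U$, and hence on $\Omega$.
\end{proof}

\begin{theorem}\label{thm:flag}
Every vector bundle of finite rank on $\Fl$ has a filtration by subbundles whose successive quotients are line bundles of non-increasing level.
\end{theorem}

\begin{proof}
Let the $a_k$ be the Chern roots of $\iota^*V$. They are real by Theorem \ref{thm:roots}(1), and they satisfy condition (1) of Proposition \ref{prop:criterion} by Lemma \ref{lemma:compare}. A nonzero map $M\to\bigwedge^eV$ is nonzero at $o$ after a translation, so its pullback by $\iota$ is nonzero. Condition (2) then follows from Theorem \ref{thm:roots}(2).
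\end{proof}

Let $P\supset I$ be a parahoric subgroup, and let $q:\Fl\to LG/P$ be the projection.

\begin{lemma}\label{lemma:socle}
Let $V\neq0$ be a vector bundle on an open subset of $LG/P$ containing $q(S_1)$, and suppose that $q^*V$ extends to $\Fl$. Let $k$ be the largest level in the filtration of this extension. Then there is an irreducible homogeneous bundle $\SV$ of level $k$ such that $\Hom(\SV,V)\neq0$ and
$$\SV\otimes\Hom(\SV,V)\too V$$
is injective on every fiber. Its pullback extends to a map on $\Fl$ which is injective on every fiber, and whose cokernel has all its levels at most $k$.
\end{lemma}

\begin{proof}
Let $V'$ be the extension. By Lemma \ref{lemma:skeleton}, a homomorphism between bundles on $\Fl$ which is defined on an open set containing $S_1$ extends to $\Fl$.

If $L\to L'$ is a nonzero map of line bundles on $\Fl$, then restriction to general lines shows that $L\cong L'$ or $\nu(L)<\nu(L')$. Let $\SC$ be the category of iterated extensions of line bundles of level $k$. It follows, by induction on the ranks, that every morphism in $\SC$ has constant rank, with kernel and cokernel in $\SC$. It also follows that a map from an object of $\SC$ to $V'$ lands in the subbundle formed by the steps of level $k$.

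Let $L\subset V'$ be the first step of the filtration. On the fiber $P/I$ it is a subbundle of a trivial bundle. By the Borel--Weil theorem, $\SV=(q_*L^{-1})^*$ is an irreducible homogeneous bundle, and $q^*\SV$ belongs to $\SC$. Restriction to the canonical subbundle $L\subset q^*\SV$ gives an isomorphism
\begin{equation}\label{eq:adjoint}
\Hom(\SV,V)\cong\Hom(L,V')\ne0.
\end{equation}

Let $L'$ be any line bundle of level $k$. Since the levels agree, $LG$ acts on $\Hom(L',q^*\SV)$. This space injects into the fiber at $o$, so a sufficiently deep congruence subgroup acts trivially on it. Every proper normal subgroup of $G(\CC((z)))$ is central \cite{Ti64}, hence the whole action is trivial. Thus each map $L'\to q^*\SV$ is equivariant. An irreducible representation has a unique $I$-stable line, so each nonzero such map is a multiple of the canonical inclusion of $L$.

The kernel of $q^*\SV\otimes\Hom(\SV,V)\to V'$ belongs to $\SC$. If it were nonzero, it would contain a line bundle of level $k$, necessarily of the form $L\otimes\varphi$ with $\varphi\neq0$. This contradicts \eqref{eq:adjoint}.
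\end{proof}

\begin{theorem}\label{thm:main}
Every vector bundle of finite rank on $LG/P$ has a filtration by subbundles whose successive quotients are irreducible homogeneous bundles of non-increasing level.
\end{theorem}

\begin{proof}
This follows from Lemma \ref{lemma:socle} by induction on the rank.
\end{proof}

\begin{corollary}\label{cor:split}
A vector bundle on $\Gr$ whose rank is less than the dimension of every nontrivial representation of $G$ is a direct sum of line bundles.
\end{corollary}

\begin{proof}
The quotients in Theorem \ref{thm:main} are powers of $\SL$ with non-increasing exponents, and $H^1(\Gr,\SL^k)=0$ for $k\ge0$ \cite{Ma88,Ku02}.
\end{proof}

\section{Vector bundles on moduli spaces in large genus}\label{section:genus}

We first put Theorem \ref{thm:flag} in a finite form.

\begin{proposition}\label{prop:finite}
Given $G$, $n$ and $D$, there exists $m\geq2$ with the following property. Let $V$ be a vector bundle of rank $n$ on an open set containing $S_m$. Suppose that the splitting degrees of $V$ on the $\ell_i$ and the numbers $c_2(V)\cdot Z_{ij}$ all lie in $[-D,D]$. Then $V$ extends to a vector bundle on $\Fl$.
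\end{proposition}

\begin{proof}
Suppose that there is a counterexample $V_m$ on $\Omega_m\supset S_m$ for each $m\geq2$.

Fix $Z_w\supset S_2$. We claim that the bundles $V_m|_{Z_w}$, for $m\ge\dim Z_w$, form a bounded family. By the Borel fixed point theorem, a complete intersection curve in $Z_w$ degenerates under $I$ to a cycle supported on $S_1$. The bundle $V_m^*\otimes H^{D+1}$ is ample on $S_1$, so it is ample on a general complete intersection curve. This bounds $\mu_{\max}(V_m|_{Z_w})$. Moreover, $c_1$ and $c_2$ take finitely many values, and so do the first three coefficients of the Hilbert polynomial. Reflexive sheaves on a normal projective variety with these coefficients fixed and with $\mu_{\max}$ bounded form a bounded family, by the theorem of Maruyama and Langer \cite[Theorem 4.4]{La04}. This proves the claim.

Choose a nonprincipal ultrafilter on the set of indices $m$, and let $K$ be the corresponding ultrapower of $\CC$. By boundedness, the $V_m|_{Z_w}$ define a $K$-point of a parameter scheme of finite type, and so a vector bundle on $Z_w\otimes K$. Isomorphism is a constructible condition. Hence these bundles are compatible along a cofinal chain of Schubert varieties, and they define a vector bundle on $\Fl\otimes K$. The field $K$ is isomorphic to $\CC$ and $\Fl$ is defined over $\QQ$, so Theorem \ref{thm:flag} applies. It gives a filtration with line bundle quotients $L_1,\ldots,L_n$, of levels $a_1\ge\cdots\ge a_n$. Having such a filtration on $Z_w$ is also constructible. So for each $w$, the bundle $V_m|_{Z_w}$ has one for all $m$ in a set of the ultrafilter.

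We check the hypotheses of Proposition \ref{prop:criterion} for these $V_m$, when $w$ is large. Condition (1) holds because $Z_w\supset S_2$. If $M$ maps nontrivially to $\bigwedge^eV_m$, then restriction to general lines gives $\deg(M|_{\ell_i})\le nD$ for all $i$. So the pairs $(M,e)$ which could violate (2) lie in a finite set, independent of $m$. For these pairs, all the line bundles $L_{k_1}\otimes\cdots\otimes L_{k_e}\otimes M^{-1}$ with $k_1<\cdots<k_e$ have negative level. By \eqref{eq:eta}, their pullbacks to $Z_N\subset\Fl_{\mathrm{SL}_2}$ have negative degree when $N$ is large, and so they have no sections.

Take $Z_w\supset\iota(Z_N)$. Then $\iota^*(\bigwedge^eV_m\otimes M^{-1})$ has no section on $Z_N$. By semicontinuity, the same is true with $\gamma\circ\iota$ in place of $\iota$, for general $\gamma\in LG$. So every map $M\to\bigwedge^eV_m$ on $\Omega_m$ vanishes at a general point, and (2) holds. Hence $V_m$ extends to $\Fl$, which is a contradiction.
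\end{proof}

Now let $G=\mathrm{SL}_r$, let $X$ have genus $g\geq2$, and fix $x\in X$. After tensoring with a line bundle, we may assume that $\xi$ is trivial on $X\setminus\{x\}$. Take a bundle $E$ in $\SM(X,r,\xi)$ and a formal trivialization of it at $x$. The modifications of $E$ at $x$ with the same determinant are then parametrized by $\Gr$. By the uniformization theorem \cite{BL94,LS97}, this gives
$$\SM(X,r,\xi)=[\Gamma\backslash\Gr],\qquad\Gamma\cong\mathrm{SL}_r(\SO(X\setminus\{x\})).$$
The ind-group $\Gamma$ is reduced and irreducible, with Lie algebra $\mathfrak{sl}_r\otimes\SO(X\setminus\{x\})$. The determinant line bundle pulls back to $\SL$, and $S^\lambda(\SE_x)$ pulls back to $\SV_\lambda$. The Schubert curve of $\Gr$ maps to a Hecke curve through $E$. There are one or two Schubert surfaces in $\Gr$, according as $r=2$ or $r>2$.

\begin{definition}\label{def:height}
A vector bundle $V$ on $\SM^s(X,r,\xi)$ has \emph{height at most $D$} if the following holds for some choice of $x$, $E$ and the trivialization. The Schubert surfaces of $\Gr$ parametrize only stable bundles, and the values of $c_2(V)$ on them, as well as the splitting degrees of $V$ on the Schubert curve, lie in $[-D,D]$.
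\end{definition}

\begin{theorem}\label{thm:genus}
Given $r\ge2$, $n$ and $D$, there exists $g_0$ such that, if $g\ge g_0$, every vector bundle of rank $n$ and height at most $D$ on $\SM^s(X,r,\xi)$ has a filtration by subbundles with successive quotients of the form
$$\SL^k\otimes S^{\lambda_1}(\SE_{x_1})\otimes\cdots\otimes S^{\lambda_s}(\SE_{x_s}),$$
where the $x_j$ are distinct points of $X$.
\end{theorem}

\begin{proof}
Let $m$ be given by Proposition \ref{prop:finite}. Choose a $G(\CC[[z]])$-stable Schubert variety $Y\subset\Gr$ containing $q(S_m)$. Consider the stack of pairs consisting of a bundle and a modification of it at $x$ lying in $Y$. Both of its projections to $\SM(X,r,\xi)$ are flat of relative dimension $\dim Y$. The non-stable locus has codimension at least $(r-1)(g-1)$. So if $(r-1)(g-1)>\dim Y$, all these modifications of a general bundle are stable. We choose $g_0$ so that this inequality holds.

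The bounds in Definition \ref{def:height} are open conditions, so we may take $E$ and its trivialization to be general. Then $V$ is a $\Gamma$-equivariant bundle on an open subset of $\Gr$ containing $q(S_m)$. By Proposition \ref{prop:finite}, $q^*V$ extends to $\Fl$. Lemma \ref{lemma:socle} gives a subbundle $\SV\otimes R\subset V$, where $R=\Hom(\SV,V)$ and $\SV$ is the pullback of some $\SL^k\otimes S^\lambda(\SE_x)$. The group $\Gamma$ acts on $R$, and the inclusion is equivariant. The action is algebraic, because evaluation at a point is injective on $R$.

Every finite dimensional irreducible representation of $\mathfrak{sl}_r\otimes\SO(X\setminus\{x\})$ is a tensor product of evaluation representations at distinct points \cite{NSS}. So $R$ contains such a representation $R_0$, and $R_0$ is the differential of the corresponding representation of $\Gamma$. The inclusion $R_0\to R$ is $\Gamma$-equivariant: its orbit map has zero differential, and is therefore constant.

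The subbundle $\SV\otimes R_0$ descends to a subbundle of $V$ of the stated form. The pullback of the quotient again extends to $\Fl$, so the argument can be repeated. This completes the proof.
\end{proof}

\begin{remark}
For a slope semistable $V$, the condition on the splitting degrees follows from a bound on $c_1(V)$, by the argument of Grauert and M\"ulich. Indeed, pull $V$ back to the bundle of full flags of $\SE_x$, which is generically fibered by Hecke curves. On these curves, the relative tangent bundle of the flag bundle is an iterated extension of line bundles of degrees $0$, $-1$ and $-2$. If two consecutive general splitting degrees of $V$ differed by more than two, the corresponding step of the relative Harder--Narasimhan filtration would have zero second fundamental form. It would then descend to a subsheaf destabilizing $V$.
\end{remark}

\begin{remark}
Take $n=r$ in Theorem \ref{thm:genus}. In large genus, a bundle of rank $r$ and height at most $D$ which has no proper nonzero subbundle is, up to a line bundle, either $\SE_x$ or $\SE_x^*$ for some $x\in X$. Thus, within this range and up to twist and duality, the family parametrized by the curve in \cite{NR75,LN05} accounts for all such bundles.
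\end{remark}

\end{document}
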